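\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\op}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\erf}{erf}
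\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Cutoff and limit profile for the zero-range process\\ on the torus in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the symmetric zero-range process on the $d$-dimensional discrete torus of side $N$, at density $\rho>0$, when the increments of the jump rate are bounded away from zero and infinity. We prove that it has a total variation cutoff at time $dN^2\log N/(8\pi^2\Phi'(\rho))$, with a window of order $N^2$, where $\Phi$ is the nonlinearity of the hydrodynamic equation. We also determine the limit profile, from the worst initial configuration and from every convergent sequence of initial configurations. The profile is Gaussian, and its shift is read from the long-time behaviour of the nonlinear equation. The proof rests on a semigroup estimate, with a polynomial rate, for a random linear equation that governs the ratios of the density of the process.
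\end{abstract}

\noindent\textbf{MSC2020 subject classification:} 60K35, 60J27, 82C22, 35B27.

\section{Introduction}

The aim of this paper is to find the time at which a conservative particle system reaches equilibrium when its macroscopic evolution is a nonlinear diffusion,
\begin{equation}\label{pde}
\partial_tu=\Delta\Phi(u),\qquad (t,x)\in\RR_+\times\TT^d,\quad \TT^d=\RR^d/\ZZ^d .
\end{equation}
The system is the symmetric zero-range process $(\eta_t)$ on $\TT_N=(N^{-1}\ZZ/\ZZ)^d$. In the diffusive time scale its generator is
\begin{equation}\label{gen}
LF(\eta)=N^2\sum_{x\in\TT_N}\sum_{y\sim x}g(\eta(x))\big[F(\eta-\delta_x+\delta_y)-F(\eta)\big],
\end{equation}
where:
\begin{itemize}
\item $\eta(x)$ is the number of particles at $x$, $\delta_x$ is one particle at $x$, and $y\sim x$ means that $x$ and $y$ are neighbours;
\item the rate $g$ vanishes at $0$, and its increments lie between two positive constants;
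\item the conserved number $n$ of particles satisfies $\rho_N:=n/N^d\to\rho\in(0,\infty)$.
\end{itemize}
Let $d_N(t)$ be the total variation distance to equilibrium at time $t$, maximized over the initial configuration. The cutoff problem asks whether $d_N$ drops from $1$ to $0$ during a time that is negligible compared with the mixing time. We answer it by proving (Corollary \ref{cor}) that for every $s\in\RR$,
\[
d_N\Big(\frac{d\log N}{8\pi^2\Phi'(\rho_N)}+s\Big)\longrightarrow
\erf\big(c_*e^{-4\pi^2\Phi'(\rho)s}\big),
\]
with a constant $c_*\in(0,\infty)$ defined through \eqref{pde}. Theorem \ref{main} gives the corresponding limit for arbitrary initial configurations.

Part of our method resembles the semigroup approach to particle systems \cite{FLO}, in the quantitative form given by Simon and Olivera \cite{SO}. These authors mollify at a scale that is a power of $N$ and compare the microscopic and limiting evolutions in mild form. They split the difference into a drift, a commutator and a martingale, and choose a norm in which Gronwall's lemma closes. This gives a polynomial rate, where compactness would give only convergence. Such a rate is what the cutoff problem requires, since errors accumulate during a time of order $\log N$.

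In \cite{SO} the scheme is applied to the empirical measure. That object does not control the total variation distance, and at the mixing time its signal is no larger than its noise. We work with another field. If $h_t$ is the density of the law of $\eta_t$, the function $x\mapsto h_t(\zeta+\delta_x)$ is an average of solutions of
\[
\partial_t\Lambda_t(x)=\big[g(\zeta_t(x)+1)-g(\zeta_t(x))\big]\,\Delta_N\Lambda_t(x),
\]
where $\zeta_t$ is the process with one particle fewer. This equation is linear and has no additive noise. The error made in homogenizing it is therefore proportional to the current oscillation of the solution. We can thus follow $\Lambda_t$ until its oscillation is of order $N^{-d/2}$, which is when mixing occurs.

\subsection*{Related works}

For the rates considered here, the spectral gap \cite{LSV} and the logarithmic Sobolev constant \cite{DPP} of \eqref{gen} are of order one. This bounds the mixing time by $C\log N$. Cutoff for zero-range dynamics on the complete graph was proved by Merle and Salez \cite{MS}, Hermon and Salez \cite{HS} and Tran \cite{Tran}. Criteria based on curvature, initiated in \cite{Sal}, detect cutoff in other chains without locating it.

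In diffusive geometries, the closest result is Lacoin's Gaussian profile for exclusion on the circle \cite{Lac}, a model related to the constant-rate zero-range process on the circle. See also \cite{Chen,GJMM} for exclusion and \cite{QS} for binomial splitting. In these exclusion and splitting models the mean density solves a closed linear equation, so the slow eigenfunctions are explicit. This is not so for \eqref{gen} with nonlinear $g$. To our knowledge, the cutoff time and the profile were not known for any nonlinear $g$ in our class, even for $d=1$.

The idea of obtaining a profile by comparison with a slightly tilted equilibrium measure appears in \cite{Lac,GJMM}. Refinements of Yau's entropy method \cite{Yau} give fluctuation theorems for exclusion models in dimension $d\le3$ \cite{JM,LS}, and rates in the zero-range hydrodynamic limit are given in \cite{MMM} for $d\le2$. These results do not approximate the law in total variation. The second-class particle was used to prove contraction in \cite{HS,CMS}, and \cite{DGR} proves invariance principles for balanced walks in stationary zero-range environments. The use of homogenization to study the linear response of an interacting system goes back to Naddaf and Spencer \cite{NS}.

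\subsection*{Outline of the paper}

Section \ref{sec:res} contains the assumptions, the results and some examples. Section \ref{sec:pre} collects the tools and derives the equation for $\Lambda$. Theorem \ref{main} is proved in Section \ref{sec:proof} and Corollary \ref{cor} in Section \ref{sec:cor}. The intermediate results, including the polynomial estimate, are proved in Appendix \ref{app}.

\section{Main results and examples}\label{sec:res}

\subsection{Notation}

\begin{itemize}
\item For a function $v$ on $\TT_N$ we set $\langle v\rangle=N^{-d}\sum_xv(x)$, $\|v\|_p=\langle|v|^p\rangle^{1/p}$, $\osc v=\max v-\min v$, and
\[
\Delta_Nv(x)=N^2\sum_{y\sim x}\big(v(y)-v(x)\big),\quad
\|\nabla v\|_2^2=-\langle v\Delta_Nv\rangle,\quad
[v]_\alpha=\sup_{x\ne y}\frac{|v(x)-v(y)|}{|x-y|^\alpha},
\]
where $|x-y|$ is the distance in $\TT^d$.
\item On both $\TT^d$ and $\TT_N$, $\Pi$ is the orthogonal projection on the span of $\cos2\pi x_i$ and $\sin2\pi x_i$, $1\le i\le d$.
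\item $\Omega_k$ is the set of configurations with $k$ particles. Lipschitz functions of configurations refer to the distance $|\eta-\eta'|=\sum_x|\eta(x)-\eta'(x)|$, and
\[
\cW(\mu,\mu')=\sup\{\mu(F)-\mu'(F):\ F\text{ is $1$-Lipschitz}\}.
\]
Relative entropy is denoted by $H(\mu|\mu')$, and $\|\mu-\mu'\|_\TV=\sup_E|\mu(E)-\mu'(E)|$.
\item $\erf(r)=\frac2{\sqrt\pi}\int_0^re^{-y^2}\dd y$. The positive constants $c,C$ may change between occurrences. Unless stated otherwise they depend only on $d,g,\rho$. We always take $N$ large enough.
\end{itemize}

\subsection{Setting and hypotheses}

\begin{assumption}\label{ass}
The dimension $d\ge1$ is arbitrary.
\begin{enumerate}
\item \emph{(Jump rate)} $g(0)=0$, and there are $0<a_-\le a_+<\infty$ such that
\[
a(k):=g(k+1)-g(k)\in[a_-,a_+]\qquad\text{for all }k\ge0 .
\]
\item \emph{(Density)} $n=n_N$ satisfies $\rho_N=n/N^d\to\rho\in(0,\infty)$.
\end{enumerate}
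\end{assumption}

Write $g(k)!=g(1)\cdots g(k)$ and $g(0)!=1$. For $\varphi:\TT_N\to(0,\infty)$, let $\nu_\varphi$ be the product probability measure with weights proportional to $\prod_x\varphi(x)^{\eta(x)}/g(\eta(x))!$, and let $\nu^k_\varphi=\nu_\varphi(\,\cdot\,|\Omega_k)$. Since $g(k)\ge a_-k$, the marginals of $\nu_\varphi$ have all exponential moments. For constant $\varphi$ the measure $\nu_\varphi$ is reversible, and $\nu^k:=\nu^k_\varphi$ does not depend on $\varphi$. It is the equilibrium on $\Omega_k$.

Let $\Phi(r)$ be the constant $\varphi$ for which $\eta(x)$ has mean $r$, and let $\chi(r)$ be the corresponding variance. The function $\Phi$ is smooth on $(0,\infty)$. Both the mean of $g(\eta(x))$ and its covariance with $\eta(x)$ equal $\Phi(r)$, and
\[
\Phi'(r)=\Phi(r)/\chi(r)\in[a_-,a_+].
\]
We set
\[
\chi=\chi(\rho),\qquad\gamma=4\pi^2\Phi'(\rho),\qquad t_N=\frac{d\log N}{8\pi^2\Phi'(\rho_N)} .
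\]
Initial configurations may be concentrated, so \eqref{pde} must be solved with measure data. Let $\mathcal M_\rho$ be the set of nonnegative measures of mass $\rho$ on $\TT^d$, with the weak topology.

\begin{proposition}\label{prop:pde}
The solution map of \eqref{pde}, defined on smooth positive data of mass $\rho$, extends uniquely to a continuous map $u_0\mapsto(u_t)_{t\ge1}$ from $\mathcal M_\rho$ to $C^\infty([1,\infty)\times\TT^d)$. For $t\ge1$ we have $c\le u_t\le C$, and each derivative of $u$ is bounded uniformly in $t$ and $u_0$. There is a function $A[u_0]$ in the range of $\Pi$ such that
\begin{equation}\label{amp}
\big\|u_t-\rho-e^{-\gamma t}A[u_0]\big\|_{C^1}\le Ce^{-3\gamma t/2},\qquad t\ge1 .
\end{equation}
Moreover $A_*:=\sup_{u_0\in\mathcal M_\rho}\|A[u_0]\|_{L^2(\TT^d)}$ is positive and finite.
\end{proposition}

The proof is in Appendix \ref{app:pde}.

\subsection{Statement of the results}

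\begin{theorem}\label{main}
Under Assumption \ref{ass}, let $\xi^N\in\Omega_n$ be configurations whose empirical measures $N^{-d}\sum_x\xi^N(x)\delta_x$ converge weakly to $u_0\in\mathcal M_\rho$. Let $\mu_t$ be the law of $\eta_t$ when $\eta_0=\xi^N$. For $s\in\RR$ put
\[
\varphi_*=1+N^{-d/2}e^{-\gamma s}A[u_0]/\chi .
\]
Then, as $N\to\infty$,
\begin{equation}\label{tilt}
\|\mu_{t_N+s}-\nu^n_{\varphi_*}\|_\TV\longrightarrow0
\end{equation}
and
\begin{equation}\label{profile}
\|\mu_{t_N+s}-\nu^n\|_\TV\longrightarrow
\erf\Big(\frac{\|A[u_0]\|_{L^2}}{\sqrt{8\chi}}\,e^{-\gamma s}\Big).
\end{equation}
\end{theorem}

Let $d_N(t)=\max_{\xi\in\Omega_n}\|\PP_\xi(\eta_t\in\cdot)-\nu^n\|_\TV$ and $t^N_{\rm mix}(\eps)=\inf\{t:d_N(t)\le\eps\}$.

\begin{corollary}\label{cor}
Under Assumption \ref{ass}, for all $s\in\RR$ and $\eps\in(0,1)$,
\[
d_N(t_N+s)\longrightarrow\erf\Big(\frac{A_*e^{-\gamma s}}{\sqrt{8\chi}}\Big),\qquad
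t^N_{\rm mix}(\eps)=t_N+\frac1\gamma\log\frac{A_*}{\sqrt{8\chi}\,\erf^{-1}(\eps)}+o(1).
\]
\end{corollary}

\begin{remark}
For the process without the factor $N^2$ in \eqref{gen}, all times are multiplied by $N^2$. Bounded rates are not covered by Assumption \ref{ass}. We give no rate in \eqref{profile}, and for nonlinear $g$ we do not identify the measures that maximize $\|A[u_0]\|_{L^2}$.
\end{remark}

\subsection{Examples}

\begin{enumerate}
\item \textsc{Independent walks.} If $g(k)=k$, then $\Phi(r)=r$, $\chi=\rho$, $A[u_0]=\Pi u_0$ and $A_*=\rho\sqrt{2d}$. We recover the classical profile $\erf(\frac12\sqrt{d\rho}\,e^{-4\pi^2s})$.
\item \textsc{Affine rates.} The rates $g(k)=(k+b)\mathbf 1_{k\ge1}$ are admissible for all $b>-1$. For $b=1$, $\Phi$ is the inverse of $R(\varphi)=\varphi/(1-e^{-\varphi})-1$, and $t_N=dR'(\Phi(\rho_N))\log N/(8\pi^2)$.
\item \textsc{Oscillating rates.} Neither convexity nor closeness to a linear function is needed. For instance, the increments $a(k)$ may alternate between any two positive values.
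\end{enumerate}

\section{Preliminaries}\label{sec:pre}

\subsection{Linear equations with rough coefficients}

We use the parabolic Harnack inequality of Krylov and Safonov \cite{KS} and its lattice version. The latter is due to Kuo and Trudinger \cite{KT} in discrete time; see \cite{DG} for continuous time. It reads as follows. Let $b(t,x)$ be measurable with values in $[b_-,b_+]\subset(0,\infty)$, and let $R\ge1$. If $w$ solves $\partial_tw=b\,\Delta_{\ZZ^d}w$ in $(0,4R^2)\times B_{2R}$, and is nonnegative there and on the boundary, then
\[
\sup_{(R^2,2R^2)\times B_R}w\le C(d,b_\pm)\inf_{(3R^2,4R^2)\times B_R}w .
\]
The case $d=1$ follows from $d=2$ by adding a variable. We take $b_-=a_-/2$ and $b_+=2a_+$.

\begin{lemma}\label{lem:har}
There is $\alpha\in(0,1)$ such that every solution of $\partial_tW=b\,\Delta_NW$ on $\TT_N$, with $b\in[b_-,b_+]$, satisfies
\begin{equation}\label{hol}
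[W_t]_\alpha\le Ce^{-ct}\osc W_0\qquad(t\ge\tfrac12).
\end{equation}
If $W_0\ge0$, then also
\begin{equation}\label{har}
\max W_t\le C\min W_t\quad(t\ge\tfrac12),\qquad[W_t]_\alpha\le Ce^{-ct}\min W_t\quad(t\ge1).
\end{equation}
The same holds for classical solutions of $\partial_tW=b\,\Delta W$ on $\TT^d$.
\end{lemma}

\begin{proof}
Chaining the Harnack inequality for the periodic extension, and using the maximum principle, gives the first bound in \eqref{har}. Applied to $W-\min W_t$, this bound gives $\osc W_{t+1/2}\le(1-c)\osc W_t$. The usual iteration of the Harnack inequality on shrinking cylinders gives $[W_t]_\alpha\le C\osc W_{t-1/2}$, and \eqref{hol} follows. For the last bound, use \eqref{hol} from time $1/2$ and $\osc W_{1/2}\le C\min W_{1/2}\le C\min W_t$.
\end{proof}

Fix $\beta=\alpha/2$ and $\vartheta=\alpha/(2\alpha+2d)$. We have
\begin{equation}\label{interp}
\|w\|_\infty+[w]_\alpha\le C_0\quad\Longrightarrow\quad[w]_\beta\le C(C_0)\,\|w\|_1^\vartheta .
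\end{equation}
Indeed $|w|\ge\frac12\|w\|_\infty$ on a ball of radius $c\|w\|_\infty^{1/\alpha}$, so $\|w\|_1\ge c\|w\|_\infty^{1+d/\alpha}$, while $[w]_\beta^2\le2\|w\|_\infty[w]_\alpha$.

For a linear operator $T$ that maps constants to constants, set
\[
\op T=\sup\{[Tv]_\beta:\ [v]_\beta\le1\}.
\]
This seminorm is submultiplicative, and it is the one in which Gronwall's lemma will close. It ignores constants, which do not decay. It allows us to mollify the data because $\beta>0$, and to interpolate the output because $\beta<\alpha$.

The limiting semigroup is $P_t=e^{t\bar a\Delta_N}$, with $\bar a=\Phi'(\rho_N)$. Its spectral gap is $\gamma_N=2N^2(1-\cos\frac{2\pi}N)\,\bar a$, so that
\begin{equation}\label{gN}
\gamma_N\to\gamma,\qquad N^{d/2}e^{-\gamma_N(t_N+s)}\to e^{-\gamma s}.
\end{equation}
Translation invariance for $t\le1$ and Fourier expansion for $t\ge1$ give $\op{P_t}\le Ce^{-\gamma_Nt}$ for all $t\ge0$. For $t\ge1$ we also have
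\begin{equation}\label{heat}
\|\Delta_NP_tv\|_2\le Ce^{-\gamma_Nt}\osc v,\qquad
\|\nabla(P_tv-e^{-\gamma_Nt}\Pi v)\|_2\le Ce^{-3\gamma_Nt/2}\osc v .
\end{equation}

\subsection{Product measures}

In this subsection $\varphi$ takes values in a fixed compact subset of $(0,\infty)$, on which the constants may depend. For $F$ $1$-Lipschitz and $|\lambda|\le1$,
\begin{equation}\label{conc}
\nu_\varphi\big(e^{\lambda(F-\nu_\varphi F)}\big)\le e^{C\lambda^2N^d}.
\end{equation}
To see this, reveal the sites one at a time. The martingale increment at $x$ is bounded by $\eta(x)+C$, so it contributes a factor at most $1+C\lambda^2$. The entropy inequality then gives $\cW(\mu,\nu_\varphi)\le H(\mu|\nu_\varphi)/\lambda+C\lambda N^d$ for $0<\lambda\le1$. In particular,
\begin{equation}\label{ent}
H(\mu|\nu_\varphi)=o(N^d)\quad\Longrightarrow\quad\cW(\mu,\nu_\varphi)=o(N^d).
\end{equation}
Next, let $N^{d/2}\le r=o(N^d)$, and let $k$ be within $r$ of the mean number of particles under $\nu_\varphi$. Then
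\begin{equation}\label{mass}
\nu_\varphi(\Omega_k)\ge e^{-Cr}.
\end{equation}
Indeed, by Chebyshev's inequality some $k'$ with $|k'-k|\le Cr$ satisfies $\nu_\varphi(\Omega_{k'})\ge c/r$. Moreover,
\[
\nu_\varphi\Big(\mathbf 1_{\Omega_{j+1}}\sum_xg(\eta(x))\Big)=\nu_\varphi(\Omega_j)\sum_x\varphi(x),
\]
so $\nu_\varphi(\Omega_{j+1})/\nu_\varphi(\Omega_j)\in[c,C]$ when $j$ is of order $N^d$.

\subsection{The second-class particle and the equation for $\Lambda$}\label{sec:lam}

For a function $F$ of configurations, put $JF(x,\zeta)=F(\zeta+\delta_x)$. Define
\[
\cL G(x,\zeta)=L[G(x,\cdot)](\zeta)+a(\zeta(x))\,\Delta_N[G(\cdot,\zeta)](x).
\]
Writing $g(\zeta(x)+1)=g(\zeta(x))+a(\zeta(x))$ in \eqref{gen} gives $JL=\cL J$. The state spaces with a given number of particles are finite, so
\begin{equation}\label{inter}
Je^{tL}=e^{t\cL}J .
\end{equation}
The operator $\cL$ generates a pair $(X_t,\zeta_t)$ in which $\zeta$ is a zero-range process. Given the path of $\zeta$, the \emph{second-class particle} $X$ is a walk with generator $a(\zeta_t(\cdot))\Delta_N$. Conditioning on this path, we obtain
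\begin{equation}\label{avg}
e^{t\cL}G(\cdot,\zeta)=\EE_\zeta[W_t],\qquad\text{where }\
\partial_rW_r=a(\zeta_{t-r})\Delta_NW_r,\quad W_0=G(\cdot,\zeta_t).
\end{equation}

Consider the process with any initial law on $\Omega_k$, and let $h_t$ be its density with respect to $\nu^k$. By reversibility $h_t=e^{tL}h_0$. Hence \eqref{har}, \eqref{inter} and \eqref{avg} give, for $t\ge1$,
\begin{equation}\label{ratio}
[Jh_t(\cdot,\zeta)]_\alpha\le Ce^{-ct}\min_xJh_t(x,\zeta),\qquad\max h_t\le\exp(Cke^{-ct}).
\end{equation}
The second bound follows from the first, because $\min h_t\le1$ and any two configurations differ by the displacement of at most $k$ particles.

From now on $h_t=\dd\mu_t/\dd\nu^n$. The definition of $\nu^n$ gives
\begin{equation}\label{palm}
g(\zeta(x)+1)\,\nu^n(\zeta+\delta_x)=\bar g\,\nu^{n-1}(\zeta),\qquad
\bar g:=\nu^n\big(g(\eta(0))\big)\in[a_-\rho_N,a_+\rho_N].
\end{equation}
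Fix $t_0\ge1$. Put $\bar h(\zeta)=\langle Jh_{t_0}(\cdot,\zeta)\rangle$ and $Z=\nu^{n-1}(\bar h)$. By \eqref{palm}, $\bar gZ=\mu_{t_0}(\langle g(\eta)\rangle)$, so $c\le Z\le C$. Let $\QQ$ be the law of the zero-range process $(\zeta_t)_{t\ge t_0}$ started from $Z^{-1}\bar h\,\nu^{n-1}$. Define $\Lambda$ by
\begin{equation}\label{lam}
\partial_t\Lambda_t=a(\zeta_t)\Delta_N\Lambda_t,\qquad
\Lambda_{t_0}=Jh_{t_0}(\cdot,\zeta_{t_0})/\bar h(\zeta_{t_0}).
\end{equation}
For any path $\zeta$, we write $S_{r,t}$ for the solution operator of this equation from time $r$ to time $t$. Since $\langle\Lambda_{t_0}\rangle=1$, \eqref{ratio} and the maximum principle imply
\begin{equation}\label{lamb}
[\Lambda_{t_0}]_\alpha\le C,\qquad\Lambda_t\ge c,\qquad\|\Lambda_t-1\|_\infty\le Ce^{-ct_0}\qquad(t\ge t_0).
\end{equation}

\begin{lemma}
For all $t\ge t_0$, $x\in\TT_N$ and $\zeta\in\Omega_{n-1}$,
\begin{equation}\label{rep}
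\nu^{n-1}(\zeta)\,h_t(\zeta+\delta_x)=Z\,\EE_\QQ\big[\Lambda_t(x)\mathbf 1_{\zeta_t=\zeta}\big].
\end{equation}
\end{lemma}

\begin{proof}
Denote the right-hand side by $\nu^{n-1}(\zeta)G_t(x,\zeta)$. The process $\Lambda$ is adapted, bounded and absolutely continuous in time. By Dynkin's formula and the product rule,
\[
\nu^{n-1}(\zeta)\,\partial_tG_t(x,\zeta)=\nu^{n-1}(\zeta)\,a(\zeta(x))\Delta_NG_t(x,\zeta)
+\sum_{\zeta'}\nu^{n-1}(\zeta')G_t(x,\zeta')L(\zeta',\zeta).
\]
By reversibility this is $\partial_tG=\cL G$. The function $Jh_t$ solves the same equation by \eqref{inter}, and the two agree at time $t_0$.
\end{proof}

\subsection{Fisher information}

For positive $\varphi$ and $F=\dd\mu_t/\dd\nu^n_\varphi$, define
\[
I(\mu_t|\varphi)=N^2\sum_x\sum_{y\sim x}\int g(\eta(x))
\Big(\sqrt{F(\eta-\delta_x+\delta_y)}-\sqrt{F(\eta)}\Big)^2\dd\nu^n_\varphi .
\]
For $v:\TT_N\to[0,\infty)$, let
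\[
\mathfrak i_\varphi(v)=N^{2-d}\sum_x\sum_{y\sim x}\varphi(x)\Big(\sqrt{v(y)/\varphi(y)}-\sqrt{v(x)/\varphi(x)}\Big)^2 .
\]
By \eqref{palm}, $I(\mu_t|\varphi)=\bar gN^d\sum_\zeta\nu^{n-1}(\zeta)\,\mathfrak i_\varphi(Jh_t(\cdot,\zeta))$. The functional $\mathfrak i_\varphi$ is convex and homogeneous of degree one. Thus \eqref{rep} and Jensen's inequality give
\begin{equation}\label{jensen}
I(\mu_t|\varphi)\le\bar gZN^d\,\EE_\QQ[\mathfrak i_\varphi(\Lambda_t)]\quad\text{for }t\ge t_0,
\qquad\text{with equality at }t=t_0 .
\end{equation}

\begin{lemma}\label{lem:tv}
If $\frac12\le\varphi\le2$, then $\|\mu_t-\nu^n_\varphi\|_\TV^2\le C\,I(\mu_t|\varphi)$.
\end{lemma}

\begin{proof}
Replace $g(\eta(x))$ by $g(\eta(x))/\varphi(x)$ in \eqref{gen}. The new generator is reversible for $\nu^n_\varphi$, and \eqref{inter} and \eqref{avg} hold with $a/\varphi$ in place of $a$. If $f$ is a nonconstant eigenfunction with eigenvalue $-\lambda$, then \eqref{hol} gives
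\[
e^{-\lambda r}\max_\zeta\osc Jf(\cdot,\zeta)\le Ce^{-cr}\max_\zeta\osc Jf(\cdot,\zeta),\qquad r\ge1 .
\]
The maximum is positive, so $\lambda\ge c$. Hence $\Var_{\nu^n_\varphi}(\sqrt F)\le CI(\mu_t|\varphi)$. The Hellinger bound $\|\mu_t-\nu^n_\varphi\|_\TV^2\le1-\nu^n_\varphi(\sqrt F)^2=\Var_{\nu^n_\varphi}(\sqrt F)$ concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

Fix $s$ and a large number $K$. We first let $N\to\infty$ and then $K\to\infty$. The constants $c,C$ may now depend on $s$, but not on $K$. The terms $o(1)$ tend to zero as $N\to\infty$ at fixed $K$. Write $\varphi_t=\Phi(u_t)$ and $\Theta=A[u_0]/\chi$.

We identify $\Lambda$ at a time $t_0\in[K,K+1]$, follow it up to time $t_N+s$, and deduce that $I(\mu_{t_N+s}|\varphi_*)\to0$.

\paragraph{Step 1: the initial value of $\Lambda$.}
We need the hydrodynamic limit from arbitrary configurations, proved in Appendix \ref{app:hyd}.

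\begin{lemma}\label{lem:hyd}
For each $t\ge1$, $\cW(\mu_t,\nu^n_{\varphi_t})=o(N^d)$.
\end{lemma}

Let $\psi_t=\dd\nu^n_{\varphi_t}/\dd\nu^n$ and $F_t=h_t/\psi_t$. By \eqref{ratio} and Proposition \ref{prop:pde}, $\log F_K$ is $C$-Lipschitz on $\Omega_n$, and it extends to all configurations with the same constant. Also $\nu^n_{\varphi_K}(\log F_K)\le0$ by Jensen's inequality. Entropy is then controlled by transport, in the spirit of \cite{PW}:
\[
H(\mu_K|\nu^n_{\varphi_K})\le\mu_K(\log F_K)-\nu^n_{\varphi_K}(\log F_K)
\le C\,\cW(\mu_K,\nu^n_{\varphi_K})=o(N^d).
\]
The inequality $FL\log F\le2\sqrt F\,L\sqrt F$ and reversibility give Yau's inequality
\[
\frac{\dd}{\dd t}H(\mu_t|\nu^n_{\varphi_t})\le-I(\mu_t|\varphi_t)+\mu_t(\Gamma_t),\qquad
\Gamma_t=\frac{L\psi_t}{\psi_t}-\partial_t\log\psi_t .
\]
The function $\Gamma_t$ has mean zero under $\nu^n_{\varphi_t}$. Up to an additive constant it equals
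\[
\sum_x\frac{g(\eta(x))\Delta_N\varphi_t(x)-\eta(x)\partial_t\varphi_t(x)}{\varphi_t(x)},
\]
which is $C$-Lipschitz. Hence $\mu_t(\Gamma_t)\le C\cW(\mu_t,\nu^n_{\varphi_t})$. This distance is at most $2n$, so dominated convergence gives $\int_K^{K+1}I(\mu_t|\varphi_t)\,\dd t=o(N^d)$.

Choose $t_0=t_0(N)\in[K,K+1]$ with $I(\mu_{t_0}|\varphi_{t_0})=o(N^d)$, and use it in \eqref{lam}. The equality in \eqref{jensen} shows that $\EE_\QQ\|\nabla\sqrt{\Lambda_{t_0}/\varphi_{t_0}}\|_2^2\to0$. By the Poincar\'e inequality on $\TT_N$, the bounded function $\Lambda_{t_0}/\varphi_{t_0}$ is close to a constant in $\|\cdot\|_2$. The condition $\langle\Lambda_{t_0}\rangle=1$ determines this constant. So, with $\hat\varphi=\varphi_{t_0}/\langle\varphi_{t_0}\rangle$, we have $\|\Lambda_{t_0}-\hat\varphi\|_1\to0$ in probability. By \eqref{interp} and \eqref{lamb},
\begin{equation}\label{omega}
\omega:=[\Lambda_{t_0}-\hat\varphi]_\beta\le C,\qquad\EE_\QQ[\omega^2]\to0 .
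\end{equation}
Finally, \eqref{amp} and $\Phi'(\rho)/\Phi(\rho)=1/\chi$ give
\begin{equation}\label{phihat}
[\hat\varphi]_\beta\le Ce^{-\gamma t_0},\qquad
\|\hat\varphi-1-e^{-\gamma t_0}\Theta\|_\infty\le Ce^{-3\gamma t_0/2}.
\end{equation}

\paragraph{Step 2: the mild formula over a logarithmic time.}
The next lemma is the quantitative core of the paper. It is proved in Appendices \ref{app:eq} and \ref{app:step}.

\begin{lemma}\label{lem:step}
Let $\ell\in[\frac12,1]$ and $\kappa\ge0$. Suppose that the law of $\zeta_0$ has density at most $\exp(\kappa N^d)$ with respect to $\nu^{n-1}$. Then
\[
\PP\Big(\op{S_{0,\ell}-P_\ell}>C(\kappa^c+N^{-c})\Big)\le CN^{-c}.
\]
\end{lemma}

Let $t\in[t_0+1,2t_N]$. Divide $[t_0,t]$ into $k=\lceil t-t_0\rceil\le C\log N$ intervals $[r_{j-1},r_j]$ of equal length $\ell\in[\frac12,1]$. Set
\[
\eps_j=\op{S_{r_{j-1},r_j}-P_\ell},\qquad z_j=e^{\gamma_N(r_j-t_0)}\op{S_{t_0,r_j}-P_{r_j-t_0}} .
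\]
By \eqref{hol}, $\eps_j\le C$ on every path. The mild formula
\[
S_{t_0,r_i}-P_{r_i-t_0}=\sum_{j=1}^iP_{r_i-r_j}\big(S_{r_{j-1},r_j}-P_\ell\big)S_{t_0,r_{j-1}}
\]
gives $z_i\le C_1\sum_{j\le i}\eps_j(1+z_{j-1})$. By the discrete Gronwall lemma,
\begin{equation}\label{gron}
1+z_k\le\exp\Big(C_1\sum_{j=1}^k\eps_j\Big).
\end{equation}
By \eqref{rep}, \eqref{lamb} and \eqref{ratio}, the law of $\zeta_r$ under $\QQ$ has density at most $C\exp(CN^de^{-cr})$. We apply Lemma \ref{lem:step} to each interval and sum. Outside an event $\mathcal B$ of probability at most $CN^{-c}\log N$,
\begin{equation}\label{good}
z_k\le Ce^{-cK}+CN^{-c}\log N .
\end{equation}

To control $z_k$ on $\mathcal B$, group the intervals into blocks of $M$ consecutive ones, with $M$ fixed and a possibly shorter last block. Condition on the past at the beginning of a block. By \eqref{ratio}, Lemma \ref{lem:step} applies to the $i$-th interval of the block, for $i\ge3$, with $\kappa=Ce^{-ci}$. So the sum of the $\eps_j$ over the block is at most $C+CMN^{-c}$ with conditional probability at least $1-CMN^{-c}$. It is always at most $CM$.

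For $N\ge N_0(M)$, the conditional expectation of $\exp(4C_1\sum_{\rm block}\eps_j)$ is therefore bounded by a constant $C_2$ that does not depend on $M$. By \eqref{gron},
\[
\EE_\QQ[z_k^4]\le C_2^{1+k/M}\le CN^{C/M}.
\]
For $M$ large, the Cauchy--Schwarz inequality now gives $\EE_\QQ[z_k^2\mathbf 1_{\mathcal B}]\to0$, uniformly in $t$.

Put $\bar\Lambda_t=P_{t-t_0}\hat\varphi$ and $\cE_t=\Lambda_t-\bar\Lambda_t$. Then
\[
\cE_t=(S_{t_0,t}-P_{t-t_0})\Lambda_{t_0}+P_{t-t_0}(\Lambda_{t_0}-\hat\varphi),
\]
so \eqref{phihat} gives
\[
e^{\gamma_Nt}[\cE_t]_\beta\le Ce^{\gamma_Nt_0}\big(z_k(e^{-\gamma t_0}+\omega)+\omega\big).
\]
Together with \eqref{omega}, \eqref{good} and $e^{(\gamma_N-\gamma)t_0}\to1$, this yields, for some $c_1>0$,
\begin{equation}\label{holest}
\sup_{t_0+1\le t\le2t_N}e^{2\gamma_Nt}\,\EE_\QQ\big[[\cE_t]_\beta^2\big]\le Ce^{-2c_1K}+o(1).
\end{equation}

\paragraph{Step 3: the gradient.}
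We have $\partial_t\cE=a\Delta_N\cE+(a-\bar a)\Delta_N\bar\Lambda$, where $a=a(\zeta_t)$. Hence $y(t)=\|\nabla\cE_t\|_2^2$ satisfies
\[
y'\le-a_-\|\Delta_N\cE\|_2^2+C\|\Delta_N\bar\Lambda\|_2^2,\qquad y\le C[\cE]_\beta\|\Delta_N\cE\|_2 .
\]
For $t\ge t_0+1$, \eqref{heat} and \eqref{phihat} give $\|\Delta_N\bar\Lambda_t\|_2\le Ce^{-\gamma_Nt}$. By Young's inequality, for any $\lambda>0$,
\[
y'+\lambda y\le C\lambda^2[\cE_t]_\beta^2+Ce^{-2\gamma_Nt}.
\]
Take $\lambda=e^{c_1K}$, with $K$ large, and integrate from $t_0+1$ to $T=t_N+s$. The initial value is at most $CN^2$, and $N^2e^{-(\lambda-2\gamma_N)T}\to0$. By \eqref{holest} and \eqref{gN},
\[
N^d\,\EE_\QQ[y(T)]\le C\lambda e^{-2c_1K}+C/\lambda+o(1)\le Ce^{-c_1K}+o(1).
\]
On the other hand, \eqref{gN}, \eqref{heat} and \eqref{phihat} give
\[
N^{d/2}\|\nabla(\bar\Lambda_T-\varphi_*)\|_2\le C\|e^{\gamma t_0}\Pi\hat\varphi-\Theta\|_2+o(1)\le Ce^{-\gamma K/2}+o(1).
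\]
Since $\Lambda_T$ and $\varphi_*$ are bounded above and away from zero,
\[
\mathfrak i_{\varphi_*}(\Lambda_T)\le C\|\nabla(\Lambda_T-\varphi_*)\|_2^2
+C\|\Lambda_T-\varphi_*\|_\infty^2\|\nabla\varphi_*\|_2^2 .
\]
By \eqref{lamb}, the last term is at most $N^{-d}(Ce^{-cK}+o(1))$. Thus \eqref{jensen} gives
\[
\limsup_{N\to\infty}I(\mu_T|\varphi_*)\le Ce^{-cK}.
\]
The left-hand side does not depend on $K$, so it vanishes. Lemma \ref{lem:tv} now proves \eqref{tilt}.

\paragraph{Step 4: the Gaussian profile.}
Let $f=\log\varphi_*-\langle\log\varphi_*\rangle$ and $Y=\sum_xf(x)\eta(x)$, so that $\dd\nu^n_{\varphi_*}/\dd\nu^n=e^Y/\nu^n(e^Y)$. We have
\[
\sum_xf(x)=0,\qquad\|f\|_\infty\le CN^{-d/2},\qquad
\chi\sum_xf(x)^2\to\varsigma^2:=\frac{e^{-2\gamma s}\|A[u_0]\|_{L^2}^2}{\chi}.
\]
With $\varphi=\Phi(\rho_N)$ and $\lambda\in\RR$,
\[
\nu^n(e^{\lambda Y})=\nu_\varphi(e^{\lambda Y})\,\frac{\nu_{\varphi e^{\lambda f}}(\Omega_n)}{\nu_\varphi(\Omega_n)} .
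\]
Taylor expansion at each site shows that the first factor tends to $e^{\lambda^2\varsigma^2/2}$. Under $\nu_{\varphi e^{\lambda f}}$ the number of particles has mean $n+O(1)$ and variance $N^d(\chi+o(1))$. The one-site laws have bounded third moments, and their characteristic functions are bounded in modulus by $e^{-c\theta^2}$ for $|\theta|\le\pi$. Fourier inversion therefore gives $\nu_{\varphi e^{\lambda f}}(\Omega_n)\sim(2\pi\chi N^d)^{-1/2}$ for each $\lambda$, and the second factor tends to $1$.

Consequently, under $\nu^n$, $Y$ converges in law to $\varsigma\mathcal N$, with $\mathcal N$ standard Gaussian, and all its exponential moments converge. It follows that
\[
\|\nu^n_{\varphi_*}-\nu^n\|_\TV\longrightarrow
\tfrac12\EE\big|e^{\varsigma\mathcal N-\varsigma^2/2}-1\big|=\erf(\varsigma/\sqrt8).
\]
With \eqref{tilt}, this proves \eqref{profile}. \qed

\section{Proof of Corollary \ref{cor}}\label{sec:cor}

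Let $\xi^N$ attain the maximum in $d_N(t_N+s)$. Every subsequence has a further subsequence along which the empirical measures converge to an element of $\mathcal M_\rho$. The proof of Theorem \ref{main} applies along subsequences, so
\[
\limsup_{N\to\infty}d_N(t_N+s)\le\erf\big(A_*e^{-\gamma s}/\sqrt{8\chi}\big).
\]
Conversely, every $u_0\in\mathcal M_\rho$ is the limit of the empirical measures of some configurations in $\Omega_n$. Applying \eqref{profile} and taking the supremum over $u_0$ gives the matching lower bound.

Since $0<A_*<\infty$, the limit decreases continuously and strictly from $1$ to $0$ as $s$ runs over $\RR$. As $d_N$ is nonincreasing, the formula for $t^N_{\rm mix}(\eps)$ follows. \qed

\appendix
\section{Intermediate lemmas}\label{app}

\subsection{The limit equation: proof of Proposition \ref{prop:pde}}\label{app:pde}

Smooth positive data give global smooth positive solutions, by the classical theory of uniformly parabolic equations. The function $\varphi=\Phi(u)$ solves $\partial_t\varphi=\Phi'(u)\Delta\varphi$. Lemma \ref{lem:har} and conservation of mass give $c\le u_t\le C$ for $t\ge\frac12$, and $\|u_t-\rho\|_\infty\le Ce^{-ct}$ for $t\ge1$. The Krylov--Safonov and Schauder estimates then bound all derivatives for $t\ge1$, uniformly in the data.

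Let $w_\alpha$ be the optimal transport cost on $\mathcal M_\rho$ for the cost $|x-y|^\alpha$. It metrizes weak convergence. Two solutions satisfy $\partial_t(u-u')=\Delta(b(u-u'))$ with a smooth $b\in[a_-,a_+]$. If $\partial_rW=b_{t-r}\Delta W$, then $\int(u_t-u'_t)W_0=\int(u_0-u_0')W_t$. By \eqref{hol},
\begin{equation}\label{pdestab}
\|u_t-u'_t\|_{L^1}\le C\,w_\alpha(u_0,u_0'),\qquad t\ge1 .
\end{equation}
With the derivative bounds, this gives the continuous extension. The estimates for $t\ge1$ pass to the limit.

Let $v=u-\rho$. The Poincar\'e inequality gives
\begin{equation}\label{l2dec}
\frac{\dd}{\dd t}\|v\|_{L^2}^2\le-2\big(\gamma-C\|v\|_\infty\big)\|v\|_{L^2}^2,
\end{equation}
so $\|v_t\|_{L^2}\le Ce^{-\gamma t}$ for $t\ge1$. By interpolation, $\|v_t\|_{C^k}\le C_ke^{-3\gamma t/4}$ for every $k$. Write $\partial_tv=\Phi'(\rho)\Delta v+\Delta G(v)$, where $G(v)=\Phi(\rho+v)-\Phi(\rho)-\Phi'(\rho)v$. Then $\|G(v_t)\|_{C^k}\le C_ke^{-3\gamma t/2}$. The eigenvalues of $-\Phi'(\rho)\Delta$ above $\gamma$ are at least $2\gamma$. Duhamel's formula therefore gives \eqref{amp} with
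\[
A[u_0]=e^\gamma\Pi v_1+\int_1^\infty e^{\gamma r}\,\Pi\Delta G(v_r)\,\dd r,
\]
and this is bounded uniformly in $u_0$.

Finally, take $u_0=\rho+\eps\cos2\pi x_1$ with $\eps$ small. Then $\|v_t\|_\infty\le C\eps e^{-ct}$ for all $t\ge0$, and \eqref{l2dec} gives $\|v_t\|_{L^2}\le C\eps e^{-\gamma t}$. Since $\|\Pi\Delta G(v)\|_{L^2}\le C\|v\|_{L^2}^2$, Duhamel's formula from time $0$ gives $A[u_0]=\eps\cos2\pi x_1+O(\eps^2)$. Hence $A_*>0$. \qed

\subsection{Hydrodynamic limit: proof of Lemma \ref{lem:hyd}}\label{app:hyd}

We use the following form of Yau's theorem \cite[Chapter 6, Theorem 1.1]{KL}. It applies because $g$ has bounded increments and the one-site laws have all exponential moments. \emph{Let $u'$ solve \eqref{pde} with smooth positive initial data, and let $\mu'_t$ be the law of the process started from $\nu_{\Phi(u_0')}$. Then $H(\mu'_t|\nu_{\Phi(u'_t)})=o(N^d)$ for every $t\ge0$.} We take $u_0'$ of mass $\rho$.

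Let $F$ be $1$-Lipschitz, $t\ge1$ and $G=e^{tL}F$. By \eqref{inter}, \eqref{avg} and \eqref{hol},
\[
|G(\zeta+\delta_x)-G(\zeta)|\le1,\qquad|G(\zeta+\delta_x)-G(\zeta+\delta_y)|\le C|x-y|^\alpha .
\]
Let $\xi'$ have law $\mu_0'$. Its empirical measure converges in probability to $u_0'$, and its number of particles differs from $n$ by $o(N^d)$ in mean. Remove the surplus particles from the larger of $\xi^N$ and $\xi'$, and match the remaining ones optimally. This gives
\[
\limsup_{N\to\infty}N^{-d}\,\cW(\mu_t,\mu_t')\le C\,w_\alpha(u_0,u_0').
\]
Next, $\cW(\mu'_t,\nu_{\Phi(u_t')})=o(N^d)$ by \eqref{ent}. The one-site laws increase stochastically with their parameter, so $\cW(\nu_{\Phi(u_t')},\nu_{\varphi_t})\le\sum_x|u_t'(x)-u_t(x)|$. Finally, \eqref{mass} gives $H(\nu^n_{\varphi_t}|\nu_{\varphi_t})=-\log\nu_{\varphi_t}(\Omega_n)=o(N^d)$, so $\cW(\nu_{\varphi_t},\nu^n_{\varphi_t})=o(N^d)$.

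Adding the four bounds and using \eqref{pdestab}, we find
\[
\limsup_{N\to\infty}N^{-d}\,\cW(\mu_t,\nu^n_{\varphi_t})\le C\,w_\alpha(u_0,u_0'),
\]
with $C$ independent of $u_0'$. It remains to let $u_0'\to u_0$. \qed

\subsection{The mean jump rate of the second-class particle}\label{app:eq}

In the rest of the appendix, $\varphi=\Phi(\rho_N)$ and $\nu=\nu_\varphi$. Define
\[
B(x,\zeta)=\EE_{x,\zeta}\big[a(\zeta_{1/N}(X_{1/N}))\big]-\bar a .
\]
This function is bounded and translation covariant. We write $B(x)$ for $B(x,\cdot)$.

\begin{lemma}\label{lem:B}
$\|B(0)\|_{L^2(\nu)}\le CN^{-1/20}$.
\end{lemma}

\begin{proof}
We show that $B$ varies little over distances larger than its range of dependence, and that its mean is small. Put
\[
q(j)=g(j)-\varphi-\bar a(j-\rho_N),\quad U=\sum_xq(\zeta(x)),\quad\tilde U=e^{L/N}U,\quad
\sigma=N^{-d}\nu(U\tilde U)\ge0 .
\]
The variable $q(\zeta(x))$ is centered, and its covariance with $\zeta(x)$ is $\varphi-\bar a\chi(\rho_N)=0$. Let $\cD_xF(\zeta)=F(\zeta+\delta_x)-F(\zeta)$. Since $\cD_xU=a(\zeta(x))-\bar a$, identity \eqref{inter} gives $\cD_x\tilde U=B(x)$. We also use
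\begin{equation}\label{ibp}
\nu\big(g(\zeta(x))F\big)=\varphi\,\nu\big(F(\cdot+\delta_x)\big).
\end{equation}

\medskip\noindent\textsc{Step 1: slow variation.}
The spectral theorem and the bound $\lambda e^{-2\lambda/N}\le Ne^{-\lambda/N}$ give $-\nu(\tilde UL\tilde U)\le N^{d+1}\sigma$. By \eqref{ibp},
\[
-\nu(\tilde UL\tilde U)=\frac{N^2\varphi}2\sum_x\sum_{y\sim x}\nu\big((B(y)-B(x))^2\big).
\]
With $\iota=(1/N,0,\dots,0)$, we obtain
\begin{equation}\label{slow}
\|B(\iota)-B(0)\|_{L^2(\nu)}\le C(\sigma/N)^{1/2}.
\end{equation}
Let $\mathsf p$ be the one-site law and $\hat q(j)=\mathsf p(j)^{-1}\sum_{i>j}q(i)\mathsf p(i)$. Since $\mathsf p(j+l)/\mathsf p(j)\le\varphi^l/g(l)!$, we have $|\hat q(j)|\le C(1+j)$. Summation by parts gives
\[
\nu\big(q(\zeta(x))F\big)=\nu\big(\hat q(\zeta(x))\,\cD_xF\big).
\]
The choice $F=\zeta(x)$ shows that $\hat q(\zeta(x))$ is centered. The choice $F=\tilde U$ shows that $\sigma=\nu(\hat q(\zeta(x))B(x))$ for every $x$.

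Average this identity over $x=j\iota$, $0\le j<l$, and replace $B(x)$ by $B(0)$ using \eqref{slow}. The variables $\hat q(\zeta(x))$ are independent, so
\[
\sigma\le Cl^{-1/2}+Cl(\sigma/N)^{1/2}.
\]
The choice $l=\lceil N^{2/5}\rceil$ gives $\sigma\le CN^{-1/5}$. The right-hand side of \eqref{slow} is therefore at most $CN^{-3/5}$.

\medskip\noindent\textsc{Step 2: the mean.}
By \eqref{ibp}, $\varphi\,\nu(B(x))=\nu((g(\zeta(x))-\varphi)\tilde U)$. The number of particles is conserved and uncorrelated with $U$, so it is uncorrelated with $\tilde U$. Summing over $x$ gives $\nu(B(0))=\sigma/\varphi=O(N^{-1/5})$.

\medskip\noindent\textsc{Step 3: the range of dependence.}
Over the process $\zeta$, run a second-class particle $V$ from $z$, so that $\zeta+\delta_V$ is a zero-range process. From $x$, run a second-class particle $X$ over $\zeta$ and a second-class particle $X'$ over $\zeta+\delta_V$. Their rates agree away from $V$, so they can be kept together until $X$ meets $V$.

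The walks $X$ and $V$ have symmetric jump rates bounded by $a_+N^2$. Apply Doob's inequality to the exponential martingale of each lifted coordinate, with parameter $\pm\sqrt N$. It bounds the probability of moving a distance $R$ before time $1/N$ by $Ce^{-cR\sqrt N}$. Thus, for every $\zeta$,
\[
|B(x,\zeta+\delta_z)-B(x,\zeta)|\le Ce^{-c\sqrt N|x-z|}.
\]
Let $R=N^{-9/20}$, and let $B^R(x,\zeta)$ be the value of $B(x,\cdot)$ after erasing all particles farther than $R$ from $x$. Erasing them one at a time gives $\|B^R(x)-B(x)\|_{L^2(\nu)}\le CN^de^{-cN^{1/20}}$. For $y=\lceil3NR\rceil\iota$, the variables $B^R(0)$ and $B^R(y)$ are independent and identically distributed. By Step 1,
\[
2\Var_\nu\big(B^R(0)\big)=\|B^R(y)-B^R(0)\|_{L^2(\nu)}^2\le C\big(N^{11/20}N^{-3/5}\big)^2=CN^{-1/10}.
\]
Together with Step 2, this proves the lemma.
\end{proof}

\subsection{The polynomial estimate: proof of Lemma \ref{lem:step}}\label{app:step}

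Write $\mathbf e_k(x)=e^{2\pi ik\cdot x}$. In Steps 1 and 3, $S$ and $S'$ are the solution operators over $[0,\ell]$ for two arbitrary coefficients $b,b'$ with values in $[a_-,a_+]$.

\medskip\noindent\textsc{Step 1: mollification.}
Let $[v]_\beta\le1$ and let $1\le M<N/2$ be an integer. Convolve $v$ on $\TT_N$ with the product Fej\'er kernel of order $M$. The result $v^M$ satisfies $\|v-v^M\|_\infty\le CM^{-\beta}$. It is a constant plus a combination of the $\mathbf e_k$, $0<|k|_\infty\le M$, with coefficients bounded by $C$. By the maximum principle,
\[
\|(S-S')v\|_1\le CM^{-\beta}+C\sum_{|k|_\infty\le M}\|(S-S')\mathbf e_k\|_1 .
\]
By \eqref{hol}, we may apply \eqref{interp} to $(S-S')v$. Therefore
\begin{equation}\label{moll}
\op{S-S'}\le C\Big(M^{-\beta}+\sum_{|k|_\infty\le M}\|(S-S')\mathbf e_k\|_1\Big)^\vartheta .
\end{equation}

\medskip\noindent\textsc{Step 2: the mild formula in equilibrium.}
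Let $\zeta_0$ have law $\nu$, and let $X_0$ be uniform and independent of $\zeta_0$. By reversibility, the random function $S_{0,\ell}\mathbf e_k$ has the same law as $x\mapsto\EE[\mathbf e_k(X_\ell)\,|\,\zeta_\cdot,X_0=x]$. Put
\[
\tilde a_r=a(\zeta_r(X_r))-\bar a,\qquad f_r=(\Delta_NP_{\ell-r}\mathbf e_k)(X_r).
\]
Dynkin's formula for $(P_{\ell-r}\mathbf e_k)(X_r)$, conditionally on the path of $\zeta$, gives
\[
\EE[\mathbf e_k(X_\ell)\,|\,\zeta_\cdot,X_0]-P_\ell\mathbf e_k(X_0)
=\EE\Big[\int_0^\ell\tilde a_rf_r\,\dd r\,\Big|\,\zeta_\cdot,X_0\Big].
\]
Hence $\EE_\nu\|(S_{0,\ell}-P_\ell)\mathbf e_k\|_1\le\EE|\int_0^\ell\tilde a_rf_r\,\dd r|$. With $\tau=1/N$, split the integral as $\mathrm I_1+\mathrm I_2+\mathrm I_3$, where
\begin{align*}
\mathrm I_1&=\int_0^\tau\tilde a_rf_r\,\dd r+\int_0^{\ell-\tau}\tilde a_{r+\tau}(f_{r+\tau}-f_r)\,\dd r,\\
\mathrm I_2&=\int_0^{\ell-\tau}\big(\tilde a_{r+\tau}-B(X_r,\zeta_r)\big)f_r\,\dd r,\qquad
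\mathrm I_3=\int_0^{\ell-\tau}B(X_r,\zeta_r)f_r\,\dd r .
\end{align*}
These play the roles of the commutator, martingale and drift terms of \cite{SO}.

For $|k|_\infty\le M$ we have $|f_r|\le CM^2$. Since $\EE|X_{r+\tau}-X_r|\le C\sqrt\tau$, we get $\EE|\mathrm I_1|\le CM^4N^{-1/2}$. The integrand of $\mathrm I_2$ is determined at time $r+\tau$ and has mean zero given the past at time $r$. Its values at times more than $\tau$ apart are thus orthogonal, and $\EE|\mathrm I_2|^2\le CM^4/N$.

For $\mathrm I_3$ we use the duality estimate of Pierre and Schmitt \cite{PS}. The density $m_r(x)=N^d\,\PP(X_r=x\,|\,\zeta_\cdot)$ solves $\partial_rm=\Delta_N(a(\zeta_r)m)$ with $m_0=1$. Therefore
\[
\frac{\dd}{\dd r}\big\langle(m-1)(-\Delta_N)^{-1}(m-1)\big\rangle
=-2\big\langle a(\zeta_r)\,m(m-1)\big\rangle\le2a_+-2a_-\|m\|_2^2,
\]
and $\int_0^\ell\|m_r\|_2^2\,\dd r\le a_+/a_-$ on every path. By the Cauchy--Schwarz inequality, stationarity and Lemma \ref{lem:B},
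\[
\EE|\mathrm I_3|\le CM^2\int_0^\ell\EE\big\langle m_r|B(\cdot,\zeta_r)|\big\rangle\,\dd r\le CM^2N^{-1/20}.
\]
Insert these bounds in \eqref{moll}, use Jensen's inequality, and take for $M$ a small power of $N$. For some $c_2>0$ we obtain
\begin{equation}\label{eqhom}
\EE_\nu\op{S_{0,\ell}-P_\ell}\le C\big(M^{-\beta}+M^{d+4}N^{-1/20}\big)^\vartheta\le CN^{-3c_2}.
\end{equation}

\medskip\noindent\textsc{Step 3: stability in the coefficient.}
We claim that
\begin{equation}\label{stab}
\op{S-S'}\le C(\delta+N^{-1})^c,\qquad\delta:=\int_0^\ell\|b_r-b'_r\|_1\,\dd r .
\end{equation}
We use the Meyers-type perturbation argument of \cite{CDF}. Let $a_0=(a_-+a_+)/2$. Let $K_p$ be the supremum over $N$ of the norm, on $L^p((0,1)\times\TT_N)$, of the map $F\mapsto a_0\Delta_NV$, where $\partial_tV=a_0\Delta_NV+F$ and $V_0=0$. The energy identity gives $K_2\le1$.

Lamberton's theorem \cite{Lam} states that a semigroup which is bounded analytic on $L^2$ and contractive on every $L^q$, $1\le q\le\infty$, has maximal $L^p$ regularity for $1<p<\infty$. Applied on the disjoint union of the tori, it gives $K_4<\infty$. By the Riesz--Thorin theorem, there is $p>2$ with $K_p(a_+-a_-)/(a_++a_-)<1$. We can then absorb the term $(b-a_0)\Delta_NV$ and obtain
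\[
\partial_tV=b\,\Delta_NV+F,\quad V_0=0\quad\Longrightarrow\quad
\|\partial_tV\|_{L^q}+\|\Delta_NV\|_{L^q}\le C\|F\|_{L^q},\qquad q\in\{2,p\}.
\]

Let $W,W'$ be the solutions with coefficients $b,b'$ and initial value $\mathbf e_k$. The estimate for $W'-\mathbf e_k$ gives $\|\Delta_NW'\|_{L^p}\le C|k|^2$. The estimate for $W-W'$ and H\"older's inequality then give
\[
\|(S-S')\mathbf e_k\|_1\le C\|(b-b')\Delta_NW'\|_{L^2}\le C|k|^2\delta^{1/2-1/p}.
\]
The claim follows from \eqref{moll}, with $M$ a small power of $(\delta+N^{-1})^{-1}$, rounded up.

\medskip\noindent\textsc{Step 4: conclusion.}
Let $\mathcal G$ be the set of configurations $\zeta$, with any number of particles, such that $\EE_\zeta\op{S_{0,\ell}-P_\ell}\le N^{-2c_2}$. By \eqref{eqhom}, $\nu(\mathcal G)\ge\frac12$. The distance $F$ to $\mathcal G$ is $1$-Lipschitz and vanishes on $\mathcal G$. Hence \eqref{conc} gives first $\nu(F)\le CN^{d/2}$, and then
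\[
\nu(F\ge rN^d)\le\exp\big(CN^{d/2}-cr^2N^d\big),\qquad0<r\le1 .
\]
By hypothesis and \eqref{mass}, the law of $\zeta_0$ is at most $\exp(\kappa N^d+CN^{d/2})\,\nu$. Take $r=C_3(\sqrt\kappa+N^{-d/4})$ with $C_3$ large. We may assume $r\le1$, since otherwise the lemma follows from the deterministic bound $\op{S_{0,\ell}-P_\ell}\le C$. Then, with probability at least $1-e^{-N^{d/2}}$, there is $\zeta'_0\in\mathcal G$ with $|\zeta_0-\zeta_0'|\le rN^d$.

On this event, run the processes from $\zeta_0$ and $\zeta_0'$ under the basic coupling, in which they make each jump together at the smaller of the two rates. Since $g$ is increasing, $|\zeta_t-\zeta'_t|$ does not increase. Thus $\|a(\zeta_t)-a(\zeta_t')\|_1\le a_+r$ for all $t$.

Let $S'$ be the solution operator associated with $\zeta'$. By \eqref{stab}, $\op{S_{0,\ell}-S'}\le C(r+N^{-1})^c$. By the definition of $\mathcal G$ and Markov's inequality, $\op{S'-P_\ell}\le N^{-c_2}$ with conditional probability at least $1-N^{-c_2}$. Adding the two bounds proves the lemma. \qed

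\begin{thebibliography}{99}\small
\bibitem{CDF} J.~A. Ca\~nizo, L.~Desvillettes, K.~Fellner, Improved duality estimates and applications to reaction-diffusion equations, \emph{Comm. Partial Differential Equations} 39 (2014).
\bibitem{CMS} P.~Caputo, F.~M\"unch, J.~Salez, Entropy and curvature: beyond the Peres--Tetali conjecture, \emph{Trans. Amer. Math. Soc.} 378 (2025).
\bibitem{Chen} J.~P. Chen, The cutoff profile for exclusion processes in any dimension, arXiv preprint (2021).
\bibitem{DPP} P.~Dai Pra, G.~Posta, Logarithmic Sobolev inequality for zero-range dynamics, \emph{Ann. Probab.} 33 (2005).
\bibitem{DG} J.-D. Deuschel, X.~Guo, Quenched local central limit theorem for random walks in a time-dependent balanced random environment, \emph{Probab. Theory Related Fields} 182 (2022).
\bibitem{DGR} J.-D. Deuschel, X.~Guo, A.~F. Ram\'irez, Quenched invariance principle for random walk in time-dependent balanced random environment, arXiv:1503.01964.
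\bibitem{FLO} F.~Flandoli, M.~Leimbach, C.~Olivera, Uniform convergence of proliferating particles to the FKPP equation, \emph{J. Math. Anal. Appl.} 473 (2019).
\bibitem{GJMM} P.~Gon\c calves, M.~Jara, R.~Marinho, O.~Menezes, Sharp convergence to equilibrium for the SSEP with reservoirs, arXiv preprint (2021).
\bibitem{HS} J.~Hermon, J.~Salez, Cutoff for the mean-field zero-range process with bounded monotone rates, \emph{Ann. Probab.} 48 (2020).
\bibitem{JM} M.~Jara, O.~Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.
\bibitem{KL} C.~Kipnis, C.~Landim, \emph{Scaling Limits of Interacting Particle Systems}, Springer, 1999.
\bibitem{KS} N.~V. Krylov, M.~V. Safonov, A property of the solutions of parabolic equations with measurable coefficients, \emph{Izv. Akad. Nauk SSSR Ser. Mat.} 44 (1980).
\bibitem{KT} H.-J. Kuo, N.~S. Trudinger, Evolving monotone difference operators on general space-time meshes, \emph{Duke Math. J.} 91 (1998).
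\bibitem{Lac} H.~Lacoin, The cutoff profile for the simple exclusion process on the circle, \emph{Ann. Probab.} 44 (2016).
\bibitem{Lam} D.~Lamberton, \'Equations d'\'evolution lin\'eaires associ\'ees \`a des semi-groupes de contractions dans les espaces $L^p$, \emph{J. Funct. Anal.} 72 (1987).
\bibitem{LS} C.~Landim, S.~Sethuraman, Non-equilibrium fluctuations of gradient exclusion processes in dimension $d\le3$, arXiv:2609.37897.
\bibitem{LSV} C.~Landim, S.~Sethuraman, S.~R.~S. Varadhan, Spectral gap for zero-range dynamics, \emph{Ann. Probab.} 24 (1996).
\bibitem{MMM} D.~Marahrens, A.~Menegaki, C.~Mouhot, A consistency-stability approach to scaling limits of zero-range processes, arXiv:2412.16714.
\bibitem{MS} M.~Merle, J.~Salez, Cutoff for the mean-field zero-range process, \emph{Ann. Probab.} 47 (2019).
\bibitem{NS} A.~Naddaf, T.~Spencer, On homogenization and scaling limit of some gradient perturbations of a massless free field, \emph{Comm. Math. Phys.} 183 (1997).
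\bibitem{PS} M.~Pierre, D.~Schmitt, Blowup in reaction-diffusion systems with dissipation of mass, \emph{SIAM J. Math. Anal.} 28 (1997).
\bibitem{PW} Y.~Polyanskiy, Y.~Wu, Wasserstein continuity of entropy and outer bounds for interference channels, \emph{IEEE Trans. Inform. Theory} 62 (2016).
\bibitem{QS} M.~Quattropani, F.~Sau, Mixing of the averaging process and its discrete dual on finite-dimensional geometries, \emph{Ann. Appl. Probab.} 33 (2023).
\bibitem{Sal} J.~Salez, Cutoff for non-negatively curved Markov chains, \emph{J. Eur. Math. Soc.} 26 (2024).
\bibitem{SO} M.~Simon, C.~Olivera, Microscopic derivation of non-local models with anomalous diffusions from stochastic particle systems, arXiv preprint (April 2024).
\bibitem{Tran} H.-Q. Tran, The mean-field zero-range process with unbounded monotone rates: mixing time, cutoff, and Poincar\'e constant, \emph{Ann. Appl. Probab.} 33 (2023).
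\bibitem{Yau} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, \emph{Lett. Math. Phys.} 22 (1991).
\end{thebibliography}

\end{document}
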